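\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\cC{{\mathcal C}}
\def\supp{\operatorname{supp}}
\def\id{\mathrm{id}}
\def\bif{\mathrm{bif}}
\def\eps{\varepsilon}

\title{Germs of Julia sets and bifurcation loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, an arbitrarily small piece of the bifurcation measure of a marked point determines the family of endomorphisms of $\P^k$ which produces it, up to algebraic correspondences, unless the equilibrium measures have continuous symmetries. For non-exceptional polynomial maps, a piece of the filled Julia set or of the generalized Mandelbrot set is enough. We deduce that the strong bifurcation locus of degree $d$ polynomials has no local holomorphic symmetry besides the obvious ones, so that it is nowhere locally a Julia set. We also obtain a theorem of Baker--DeMarco type for $k$-parameter families on $\P^k$.
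\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020): 37F80, 37F46, 37P30, 32U40}

\section{Introduction}

How much of a dynamical system can be read off from one of its fractals? Ghioca, Krieger and Nguyen \cite{GKN} proved that the Mandelbrot set is not the filled Julia set of a polynomial. Gauthier and Vigny \cite{GV} took the question to $\C^2$. They proved that the strong bifurcation locus of cubic polynomials, the Julia sets of regular polynomial endomorphisms and the Julia sets of H\'enon maps are three different kinds of sets. Their argument is global, as it starts from the uniqueness of the Green function of a compact subset of $\C^2$. They raised the problem of understanding families with similar bifurcation measures in higher dimension, and linked it to the relative Manin--Mumford conjecture of DeMarco and Mavraki \cite{DM}.

In dimension one, a small piece of the fractal often contains all the information.
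\begin{itemize}
\item Levin \cite{Levin} showed that the local symmetries of the equilibrium measure of a rational map form a discrete set, unless the map is a Latt\`es, Chebyshev or power map.
\item Dujardin, Favre and Gauthier \cite{DFG} and Ji and Xie \cite{JXlocal} showed that these symmetries come from algebraic correspondences.
\item Luo \cite{Luo} showed that the identity is the only local holomorphic symmetry of the boundary of the Mandelbrot set, using Tan Lei's similarity theorem \cite{Tan}.
\end{itemize}

The aim of this article is to prove results of this local type in all dimensions. We consider the following objects.
\begin{enumerate}
\item An endomorphism $f$ of $\P^k$ of degree $d\ge2$, its equilibrium measure $\mu_f$ and its Julia set $J_f=\supp\mu_f$. A point is \emph{exceptional} if its iterated preimages do not equidistribute towards $\mu_f$. When $f$ extends a polynomial map of $\C^k$, we call it \emph{polynomial}, and we write $K_f$ for the set of points with bounded orbit in $\C^k$.
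\item A \emph{pair} $(f,a)$ over a connected complex manifold $\Lambda$ of dimension $k$. It consists of a holomorphic family $(f_t)_{t\in\Lambda}$ of endomorphisms of $\P^k$ and of a holomorphic map $a:\Lambda\to\P^k$. Put $a_n(t)=f_t^n(a(t))$ and let $\omega$ be the Fubini--Study form. The \emph{bifurcation measure} is $\mu_a=\lim d^{-kn}a_n^*\omega^k$. The pair is \emph{polynomial} if the $f_t$ are polynomial and $a(\Lambda)\subset\C^k$. Its \emph{Mandelbrot set} is then $M_a=\{t:\ a(t)\in K_{f_t}\}$.
\item The space $\mathrm{Poly}_d\simeq\C^{d-1}$ of monic centered polynomials of degree $d$, and its \emph{strong bifurcation locus} $S_\bif$. This is the closure of the set of Misiurewicz polynomials, those whose critical points all land on repelling cycles.
\end{enumerate}

Our first result extends Luo's theorem to all degrees.

\begin{theorem}\label{tm:Sbif}
Let $d\geq2$, let $U\subset\mathrm{Poly}_d$ be a connected open set meeting $S_\bif$, and let $\sigma:U\to\mathrm{Poly}_d$ be an injective holomorphic map with $\sigma(S_\bif\cap U)=S_\bif\cap\sigma(U)$. Then $\sigma(P)(z)=\zeta^{-1}P(\zeta z)$ for some $\zeta$ with $\zeta^{d-1}=1$.

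In particular, no local biholomorphism sends a non-empty open piece of $S_\bif$ onto an open piece of the Julia set of an endomorphism of $\P^{d-1}$ or, for $d=3$, of a H\'enon map.
\end{theorem}

As in \cite{GV}, the Julia set of a H\'enon map means the support of its equilibrium measure.

The general statements need some vocabulary. A \emph{correspondence} is an irreducible algebraic subset of $\P^k\times\P^k$ of dimension $k$ which dominates both factors. It \emph{intertwines} two endomorphisms $f$ and $g$ if it is preperiodic under $f^p\times g^q$ for some $p,q\ge1$. Two pairs $(f,a)$ and $(g,b)$ over $\Lambda$ are \emph{related} if, for very general $t$, the point $(a(t),b(t))$ lies on a correspondence intertwining $f_t$ and $g_t$. Here ``very general'' means outside a countable union of proper analytic subsets.

Some maps have to be excluded, because their fractals have continuous symmetries. We say that $f$ is \emph{rigid} if there is no non-zero holomorphic vector field, on a connected open set meeting $J_f$, whose local flow in real time multiplies $\mu_f$ by constants. For $k=1$, this excludes exactly the Latt\`es, Chebyshev and power maps. Lebesgue almost every polynomial endomorphism is rigid and has no exceptional point in $\C^k$ (Proposition~\ref{pr:criterion}).

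\begin{theorem}\label{tm:sets}
Let $(f,a)$ and $(g,b)$ be polynomial pairs over $\Lambda$. Assume that, for $t$ in a set of positive $\mu_a$-measure, $f_t$ is rigid and neither $f_t$ nor $g_t$ has an exceptional point in $\C^k$. If $M_a=M_b$, then the two pairs are related.

In particular, let $f,g$ be polynomial endomorphisms without exceptional points in $\C^k$, with $f$ rigid. Let $\sigma:U\to\C^k$ be a holomorphic map on a connected open set meeting $J_f$, with $\sigma^{-1}(K_g)=K_f\cap U$. Then the graph of $\sigma$ lies on a correspondence intertwining $f$ and $g$.
\end{theorem}

The manifold $\Lambda$ may be an arbitrarily small ball, the families need not be algebraic, and their degrees may differ. Both theorems rest on the following result on measures. It answers the question of Gauthier and Vigny for marked points in families of rigid maps.

\begin{theorem}\label{tm:measures}
Let $(f,a)$ and $(g,b)$ be pairs over $\Lambda$, and let $E\subset\Lambda$ be a Borel set such that $\mu_a(E)>0$ and $f_t$ is rigid for all $t\in E$.
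\begin{enumerate}
\item If $\mu_a|_E$ and $\mu_b$ are not mutually singular, then $f_t$ and $g_t$ are intertwined for very general $t$.
\item If $\mu_b=\rho\mu_a$ for a continuous function $\rho>0$, then the two pairs are related.
\end{enumerate}
\end{theorem}

The one-dimensional proofs use conformality, through Koebe's theorem. We replace it by three arguments. First, the radius on which $a_n$ can be inverted is the boundary distance of a Stein domain spread over $\P^k$, so minus its logarithm is plurisubharmonic. This gives a similarity between parameter space and phase space without any study of Lyapunov exponents along the marked orbit. Second, a horseshoe with many branches cannot lie in a hypersurface, so it magnifies any small holomorphic discrepancy to any prescribed small size. This gives a version of Levin's theorem, and it turns approximate relations between $a$ and $b$ into exact ones. Third, a plurisubharmonic envelope converts a local equality of sets into a quantitative comparison of measures.

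Here is the closest earlier work in several variables, and the origin of the ideas we borrow.
\begin{itemize}
\item In their proof of the dynamical Andr\'e--Oort conjecture, Ji and Xie \cite{JXdao} settled the conjecture of DeMarco and Mavraki for products of non-exceptional rational maps. They prove a transversality theorem at $\mu_a$-almost every parameter for pairs on $\P^k$, and a phase--parameter similarity theorem for products. The general plan, similarity followed by local rigidity, comes from their work and from \cite{Luo,GV}.
\item Zhang \cite{Zhang} studied polynomial endomorphisms of $\C^k$ with globally the same equilibrium measure. Dujardin \cite{Duj} and Vigny \cite{Vig} did so for polynomial automorphisms.
\item Producing a flow from maps close to the identity is a classical idea, see \cite{Levin,LR}. Closed currents are used to prove algebraicity in \cite{DFG}. Bianchi and He \cite{BH1,BH2} extract relations between rational maps from inverse branches, and give a quantitative form of Levin's theorem on $\P^1$. Our envelope lemma is in the spirit of the comparison theorems of \cite{Levenberg,BT}.
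\end{itemize}

For families of rational maps, the rigidity assumption holds automatically. Recall that the bifurcation measure of a family over $\Lambda$ is $\mu_\bif=T_\bif^k$, where $T_\bif$ is the bifurcation current.

\begin{corollary}\label{cor:rational}
Let $(R_t)$ and $(R'_t)$ be holomorphic families of rational maps over $\Lambda$. If their bifurcation measures are not mutually singular, then $R_t$ and $R'_t$ are intertwined for very general $t$. For $d\ge4$, if $\sigma\neq\id$ is a biholomorphism between connected open subsets of the moduli space of degree $d$ rational maps, then $\sigma^*\mu_\bif$ and $\mu_\bif$ are mutually singular.
\end{corollary}

Arithmetic equidistribution then gives a higher-dimensional analogue of the theorem of Baker and DeMarco \cite{BD}, as predicted by \cite{DM}.

\begin{corollary}\label{cor:arith}
Let $\Lambda$ be a smooth quasi-projective variety of dimension $k$, and let $(f,a)$ and $(g,b)$ be algebraic pairs over $\Lambda$, everything being defined over $\bar\Q$. Assume that $\mu_b\ne0$ and that $f_t$ is rigid for $t$ in a set of positive $\mu_a$-measure. If $a(t)$ and $b(t)$ are both preperiodic for a Zariski dense set of parameters, then the two pairs are related.
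\end{corollary}

Two questions are not settled here. We do not classify the non-rigid endomorphisms for $k\geq2$, and we do not know whether $K_f$ and $K_g$ can be replaced by $J_f$ and $J_g$ in Theorem~\ref{tm:sets}.

Section~\ref{sec:objects} introduces the objects and explains how to pass from sets to measures. Section~\ref{sec:similar} compares parameter space with phase space, and Section~\ref{sec:phase} studies symmetries in phase space. Theorems~\ref{tm:sets} and~\ref{tm:measures} and the corollaries are proved in Section~\ref{sec:related}, and Theorem~\ref{tm:Sbif} in Section~\ref{sec:Sbif}.

\section{The objects}\label{sec:objects}

We refer to \cite{Dem,GZ} for pluripotential theory. We write psh for plurisubharmonic and CLN for the Chern--Levine--Nirenberg inequality. The letter $C$ denotes constants which may change from line to line. If $B$ is a ball, $rB$ is the concentric ball which is $r$ times as large.

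\begin{fact}\label{fact:compact}
Let $\phi_j:B\to\P^k$ be holomorphic maps on a ball of $\C^k$ such that the forms $\phi_j^*\omega$ have bounded mass. On any smaller ball, a subsequence converges locally uniformly outside a proper analytic subset.
\end{fact}

Indeed, on a smaller ball, the forms $\phi_j^*\omega$ have psh potentials which are bounded in $L^1$. These potentials can be written $\log\|\Phi_j\|$ for holomorphic lifts $\Phi_j$ of $\phi_j$. The $\Phi_j$ are then locally bounded, and no limit vanishes identically.

\subsection{Endomorphisms of $\P^k$}
A reference for this paragraph is \cite{DS}. The Green current of $f$ is $T_f=\omega+dd^c\gamma_f$, where $\gamma_f$ is H\"older continuous and depends continuously on $f$. The measure $\mu_f=T_f^k$ is mixing, gives no mass to proper analytic sets, and satisfies $f^*\mu_f=d^k\mu_f$. Repelling periodic points are dense in $J_f$. The exceptional points form a totally invariant algebraic subset of the postcritical set $\bigcup_{n\geq1}f^n(\mathrm{Crit}f)$.

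For a holomorphic map $\phi$ from a $k$-dimensional manifold to $\P^k$, we put $\phi^*\mu_f=(\phi^*T_f)^k$. This measure depends continuously on $\phi$, and it vanishes if the Jacobian of $\phi$ vanishes identically.

If $f$ is polynomial, then $G_f=\lim d^{-n}\log^+\|f^n\|$ is a H\"older continuous potential of $T_f$ on $\C^k$, and $J_f\subset K_f=\{G_f=0\}$.

\begin{fact}[Briend--Duval]\label{fact:BD}
Let $U$ be an open set meeting $J_f$ in an affine chart. There are a ball $B$ centered on $J_f$, with $3B\Subset U$, and a constant $c_0>0$ with the following property. For every $\eps>0$ and all large $n$, the map $f^n$ has at least $c_0d^{kn}$ inverse branches $3B\to\frac14B$ which are $\eps$-Lipschitz.
\end{fact}

Indeed, by \cite{BrD}, the inverse branches along almost every backward orbit are defined on some ball and contract exponentially. Choose $B$ so that this holds on $3B$, with uniform constants, for a set of positive measure of backward orbits starting in $B$. By mixing, those whose $n$-th term lies in $\frac18B$ have measure at least some $c_0>0$ for large $n$. Each branch accounts for a measure at most $d^{-kn}$.

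\subsection{Pairs}
Let $(f,a)$ be a pair of degree $d$. Locally, lift $f_t$ to a homogeneous map $F_t$ of $\C^{k+1}$ and $a$ to $\tilde a$, and put
\[A_n(t)=F_t^n(\tilde a(t)),\qquad u_n=d^{-n}\log\|A_n\|,\qquad \omega_n=dd^cu_n=d^{-n}a_n^*\omega .\]
Then $|u_N-u_n|\le Cd^{-n}$ for $N\ge n$. The forms $\omega_n$ converge to the bifurcation current $T_a$, we have $\mu_a=T_a^k$, and
\begin{equation}\label{eq:potential}
d^nT_a=a_n^*\omega+dd^c\big[\gamma_{f_t}(a_n(t))\big].
\end{equation}
Let $\tau_j:B\to\Lambda$ be injective holomorphic maps on a ball of $\C^k$ which converge to a constant $t_0$. Uniform convergence of the potentials in \eqref{eq:potential} shows that
\begin{equation}\label{eq:limit}
a_{n_j}\circ\tau_j\to\phi\quad\Longrightarrow\quad d^{kn_j}\tau_j^*\mu_a\to\phi^*\mu_{f_{t_0}}.
\end{equation}
For a polynomial pair, $G_a(t)=G_{f_t}(a(t))$ is a continuous potential of $T_a$, and $\supp\mu_a\subset M_a=\{G_a=0\}$. Throughout, $(g,b)$ is a second pair, of degree $e$.

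\subsection{Very general parameters}\label{sec:general}
The point $\theta(t)=(f_t,g_t,a(t),b(t))$ belongs to a variety defined over $\bar\Q$. Let $V$ be the smallest $\bar\Q$-subvariety containing $\theta(\Lambda)$. It is irreducible since $\Lambda$ is connected. Call $t$ \emph{generic} if $\theta(t)$ lies in no proper $\bar\Q$-subvariety of $V$. The other parameters form a countable union of proper analytic subsets, which is $\mu_a$-negligible.

If $t$ and $t'$ are generic, an automorphism of $\C$ sends $\theta(t)$ to $\theta(t')$. So, to prove that two families are intertwined for very general $t$, or that two pairs are related, it is enough to treat one generic parameter.

\subsection{From sets to measures}

\begin{lemma}\label{lm:envelope}
Let $v_1,v_2\ge0$ be continuous psh functions near a closed ball $\bar B\subset\C^k$. Assume that both measures $\nu_i=(dd^cv_i)^k$ are carried by $\{v_1=v_2=0\}$, and that $v_1\le Av_2+\eps$ on $B$, where $A,\eps>0$. Then there is a positive measure $\nu$ on $B$ such that
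\[\nu\le\nu_1,\qquad\nu\le A^k\nu_2,\qquad(\nu_1-\nu)(\tfrac12B)\le C\eps,\]
where $C$ depends only on $B$ and on an upper bound for $v_1$.
\end{lemma}

\begin{proof}
Let $v$ be the largest psh minorant of $\min(v_1,Av_2)$ on $B$, and let $\nu=(dd^cv)^k$. We have $\max(v_1-\eps,0)\le v\le v_1$, so the last inequality follows from CLN.

Recall that if $v\le w$ are bounded psh functions, then $(dd^cv)^k\le(dd^cw)^k$ on $\{v=w\}$. By balayage, $\nu$ is carried by $\{v=v_1\}\cup\{v=Av_2\}$. Hence $\nu\le\nu_1+A^k\nu_2$, and $\nu$ is carried by $\{v_1=v_2=0\}$. On this set we have $v=v_1=Av_2$, so the same inequality gives $\nu\le\nu_1$ and $\nu\le A^k\nu_2$.
\end{proof}

\begin{corollary}\label{cor:class}
If two polynomial pairs satisfy $M_a=M_b$, then $\mu_a$ and $\mu_b$ have the same negligible sets.
\end{corollary}

\begin{proof}
On a closed ball, for every $\eps>0$ there is $A$ with $G_a\le AG_b+\eps$. Apply the lemma, let $\eps\to0$, and then exchange $a$ and $b$.
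\end{proof}

\section{A bifurcation measure looks like an equilibrium measure}\label{sec:similar}

\subsection{Inverse branches in parameter space}
Let $\Lambda_0\Subset\Lambda_1\Subset\Lambda_2$ be small concentric balls, relatively compact in a chart of $\Lambda$, with $\mu_a(\Lambda_0)>0$. For $t\in\Lambda_2$, let $R_n(t)$ be the largest $r$ such that $a_n$ has an inverse branch on the Fubini--Study ball $B(a_n(t),r)$, with values in $\Lambda_2$, which sends $a_n(t)$ to $t$. We put $R_n=0$ on the critical set of $a_n$.

\begin{lemma}\label{lm:radius}
There is $C>0$ such that, for all large $M$,
\[\limsup_{n\to\infty}\mu_a\big(\Lambda_0\cap\{R_n\le e^{-2M}\}\big)\le C/M .\]
\end{lemma}

In this lemma and its proof, $e$ is the base of the exponential.

\begin{proof}
The critical set of $a_n$ is the zero set of $W=\det(A_n,\partial_1A_n,\dots,\partial_kA_n)$, and the density of $a_n^*\omega^k$ is a constant times $|W|^2\|A_n\|^{-2k-2}$. Near $\bar\Lambda_2$, we have $e^{-Cd^n}\le\|A_n\|\le e^{Cd^n}$ and $|W|\le e^{Cd^n}$. Since $\liminf\int_{\Lambda_0}\omega_n^k>0$, we also have $\sup_{\Lambda_0}|W|\ge e^{-Cd^n}$ for large $n$.

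The Stein manifold $D=\Lambda_2\setminus\{W=0\}$ is an unramified domain over $\P^k$, and $R_n$ is its boundary distance. By Takeuchi's theorem \cite{Tak}, the function $\ell=-\log R_n$ is psh on $D$. The function $R_n$ is $1$-Lipschitz for the pulled back metric, so it is locally Lipschitz on $\Lambda_2$. Where it is small and positive, it decreases at unit speed along a geodesic going to the boundary. Thus $|\nabla\ell|=e^\ell$ almost everywhere on the part of $D$ where $\ell$ is large, for the pulled back metric.

The quantitative inverse function theorem gives $R_n\ge e^{-Cd^n}|W|^2$ on $\Lambda_1$. Put $q=\log|W|^2$. Then $w=\ell+q$ is psh on $D$ and satisfies $q-C\le w\le Cd^n$ on $\Lambda_1$, so it extends to a psh function on $\Lambda_1$. The truncation
\[\ell_M:=\min(\ell,M)=w-\max(w-M,q)\]
is therefore a difference of two psh functions. Both are at most $Cd^n$ on $\Lambda_1$, and both have supremum at least $-Cd^n$ on $\Lambda_0$. Their local $L^1$ norms are thus $O(d^n)$, uniformly in $M$.

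Fix a cutoff function $0\le\chi\le1$, compactly supported in $\Lambda_1$ and equal to $1$ near $\bar\Lambda_0$. By CLN, if $Q$ is any product of $k-1$ of the forms $\omega_m$, then
\begin{equation}\label{eq:mass}
\int\chi\,|dd^c\ell_M\wedge Q|\le Cd^n .
\end{equation}

We first estimate the measure of $\{\ell\ge M\}$ for $\omega_n^k$. We use the identity $d\ell_M\wedge d^c\ell_M=\frac12dd^c\ell_M^2-\ell_Mdd^c\ell_M$ and \eqref{eq:mass}. Since $a_n^*\omega=d^n\omega_n$, we get
\[d^ne^{2M}\int_{\{M-1\le\ell<M\}}\chi\,\omega_n^k\le C\int\chi\,d\ell_M\wedge d^c\ell_M\wedge\omega_n^{k-1}\le CM^2d^n .\]
Summing over the levels $M+1,M+2,\dots$ gives
\begin{equation}\label{eq:leb}
\int_{\{\ell\ge M\}}\chi\,\omega_n^k\le Ce^{-M}.
\end{equation}

We now pass to $\mu_a$. The function $h=(\ell_{2M}-\ell_M)/M$ is continuous with values in $[0,1]$. It vanishes on $\{\ell\le M\}$ and equals $1$ on $\{\ell\ge2M\}$. For $N\ge n$, write $\omega_N^k-\omega_n^k=dd^cv\wedge Q$, where $v=u_N-u_n=O(d^{-n})$ and $Q=\sum_j\omega_N^j\wedge\omega_n^{k-1-j}$. Expanding $dd^c(\chi v)$, we find
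\begin{multline*}
\int\chi h\,(\omega_N^k-\omega_n^k)=\int\chi v\,dd^ch\wedge Q-\int hv\,dd^c\chi\wedge Q\\
-\int h\,(d\chi\wedge d^cv+dv\wedge d^c\chi)\wedge Q .
\end{multline*}
The first term is $O(1/M)$ by \eqref{eq:mass}, and the second is $O(d^{-n})$. An integration by parts shows that $dv\wedge d^cv\wedge Q$ has mass $O(d^{-n})$ on $\supp\chi$. So the third term is $O(d^{-n/2})$ by the Cauchy--Schwarz inequality. Let $N\to\infty$ and use \eqref{eq:leb}. We obtain $\int\chi h\,d\mu_a\le C/M+Cd^{-n/2}$, which proves the lemma.
\end{proof}

\subsection{Simultaneous similarity for two pairs}

\begin{proposition}\label{pr:similar}
Let $E\subset\Lambda$ be a Borel set such that $\mu_a|_E$ and $\mu_b$ are not mutually singular. There are $t_0\in E$, a ball $B$ meeting $J_{f_{t_0}}$, integers $n_j,m_j\to\infty$ and inverse branches $\tau_j:B\to\Lambda$ of $a_{n_j}$ such that:
\begin{enumerate}
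\item $\tau_j\to t_0$ uniformly, and $e^{m_j}/d^{n_j}\to\kappa>0$;
\item $b_{m_j}\circ\tau_j$ converges uniformly to an injective holomorphic map $\phi$;
\item $\phi^*\mu_{g_{t_0}}=c\,\mu_{f_{t_0}}$ on $B$, for some $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lusin's theorem, we may assume that $E$ is a compact subset of a ball $\Lambda_0$ as above, that $\mu_a(E)>0$, and that $\mu_b=\rho\mu_a$ on $E$ for a continuous function $\rho>0$ on $\Lambda$. Let $E_n$ be the $1/n$-neighborhood of $E$. Choose positive numbers $\eps_n\to0$ with $|\mu_b-\rho\mu_a|(E_n)\le\eps_n$. Let $\beta$ be the Euclidean K\"ahler form of the chart. By CLN, the measures
\[\lambda_n=(\omega_n+\beta+T_b)\wedge\omega_n^{k-1}+\eps_n^{-1}\mathbf 1_{E_n}|\mu_b-\rho\mu_a|\]
have bounded mass on $\Lambda_2$.

By Lemma~\ref{lm:radius}, there is a small $r>0$ with $\mu_a(E\cap\{R_n\ge5r\})\ge\mu_a(E)/2$ for large $n$. Cover $\P^k$ by finitely many balls of radius $r$. For one of them, say $B$, and for infinitely many $n$, we have
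\[\sum_\tau\mu_a(E\cap\tau(B))\ge1/C,\]
where $\tau$ runs over the inverse branches $4B\to\Lambda_2$ of $a_n$. These branches have disjoint images. So one of them, say $\tau_n$, satisfies
\[d^{kn}\lambda_n(\tau_n(4B))\le Cd^{kn}\mu_a(E\cap\tau_n(B)).\]
The left-hand side is at least $\int_{4B}\omega^k$. The right-hand side is bounded, by \eqref{eq:potential} and CLN. Hence both sides stay between two positive constants.

The term of $\lambda_n$ containing $\beta$ gives $\int_{4B}\tau_n^*\beta\wedge\omega^{k-1}\le Cd^{-n}$. So $\tau_n(3B)$ has diameter $O(d^{-n/2})$. As it meets $E$, it is contained in $E_n$ for large $n$. After extraction, $\tau_n\to t_0\in E$ on $3B$. By \eqref{eq:limit}, we have $d^{kn}\tau_n^*\mu_a\to\mu_{f_{t_0}}$ on $3B$, so the lower bound gives $\mu_{f_{t_0}}(\bar B)>0$. The last term of $\lambda_n$ then gives
\[d^{kn}\tau_n^*\mu_b\longrightarrow\rho(t_0)\mu_{f_{t_0}}\quad\text{on }3B .\]

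Define $m$ by $e^m\le d^n<e^{m+1}$, and extract so that $e^m/d^n\to\kappa$. The term of $\lambda_n$ containing $T_b$ shows that $e^m\tau_n^*T_b$ has bounded mass on $4B$. By \eqref{eq:potential} for $b$, the forms $(b_m\circ\tau_n)^*\omega$ have bounded mass on $3B$. Fact~\ref{fact:compact} gives a limit $\phi$ of $b_m\circ\tau_n$ outside a proper analytic subset of $2B$. By \eqref{eq:limit},
\[\phi^*\mu_{g_{t_0}}=\kappa^k\rho(t_0)\mu_{f_{t_0}}\ne0 .\]
So the Jacobian of $\phi$ does not vanish identically. It remains to replace $B$ by a small ball centered at a $\mu_{f_{t_0}}$-typical point of $2B$.
\end{proof}

\section{Local symmetries of a rigid map are algebraic}\label{sec:phase}

\subsection{Magnifying a small discrepancy}\label{sec:magnify}
Let $(f_t)$ be a family, possibly constant, and let $B$ be a ball given by Fact~\ref{fact:BD} for $f_{t_0}$. Take $p$ large and fix $N>d^{(k-1)p}$ of the inverse branches of $f_{t_0}^p$ that it provides. For $t$ in a connected neighborhood $\Omega$ of $t_0$, they persist as $\frac12$-Lipschitz inverse branches $h^1_t,\dots,h^N_t:2B\to\frac13B$ of $f_t^p$, with disjoint images. There are $s_0,L>0$ such that, if $x\in B$, $y=h_t^i(x)$ and $|y'-y|\le s_0$, then
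\begin{equation}\label{eq:expand}
y'\in h^i_t(2B)\qquad\text{and}\qquad2|y'-y|\le|f_t^p(y')-x|\le L|y'-y| .
\end{equation}

A \emph{state} is a couple of holomorphic maps $\tau:B\to\Omega$ and $\psi:B\to\C^k$. Its \emph{size} is $\sup_{\frac12B}|\psi-\id|$. A state of size at most $s_0$ has $N$ \emph{children}, defined as follows. Fix $i$. For $x\in B$, the holomorphic map $y\mapsto h^i_{\tau(y)}(x)$ sends $B$ into $\frac13B$. It has a unique fixed point $H(x)$, which depends holomorphically on $x$. The $i$-th child is
\[\tau'=\tau\circ H,\qquad\psi'(x)=f^p_{\tau'(x)}\big(\psi(H(x))\big).\]
For a constant family, this is just $\psi'=f^p\circ\psi\circ h^i$.

\begin{lemma}\label{lm:magnify}
Let $0<s\le s_0$. Every state of size less than $s$ with $\psi\ne\id$ has a descendant $(\tau',\psi')$ such that
\begin{equation}\label{eq:size}
s\le\sup_{\frac12B}|\psi'-\id|\le\sup_B|\psi'-\id|\le Ls .
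\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:expand}, along any line of descent, the first state of size at least $s$ satisfies \eqref{eq:size}. So assume that all the descendants have size less than $s$.

For a word $w\in\{1,\dots,N\}^l$, let $H_w:B\to\frac13B$ be the composition of the successive maps $H$. The $H_w$ are inverse branches of $\alpha_l(y)=f^{pl}_{\tau(y)}(y)$. They have disjoint images, because $w$ is the itinerary of any $y\in H_w(B)$ under $f^p_{\tau(y)}$. By \eqref{eq:expand}, we have $|\psi-\id|\le2^{-l}Ls$ on $H_w(B)$. Extending $w$ to an infinite word and intersecting nested compact sets, we find a zero of $\psi-\id$ in $H_w(\frac12\bar B)$.

Let $X\subset B$ be a hypersurface containing the zeros of $\psi-\id$. Each $H_w^{-1}(X)$ is a hypersurface of $B$ which meets $\frac12\bar B$, so its volume is bounded from below by Lelong's theorem. Together with CLN, this gives
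\[N^l\le C\int_{X\cap\frac13B}\alpha_l^*\omega^{k-1}\le Cd^{(k-1)pl}\]
for all $l$. This contradicts the choice of $N$.
\end{proof}

\subsection{The identity is isolated}
A \emph{symmetry} of $\mu_f$ is a holomorphic map $\psi$, defined on a connected open set meeting $J_f$, such that $\psi^*\mu_f=c\mu_f$ for some $c>0$.

\begin{proposition}\label{pr:isolated}
Let $f$ be rigid, and let $U$ be a connected open set meeting $J_f$ in an affine chart.
\begin{enumerate}
\item A sequence of symmetries on $U$ which converges locally uniformly to the identity is eventually equal to the identity.
\item Let $\psi_s=\id+s\xi+o(s)$ be holomorphic maps on $U$, defined for a sequence of values $s\to0^+$. If $|\psi_s^*\mu_f-\mu_f|(U)=O(s^\alpha)$ for some $\alpha>0$, then $\xi=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (1) fails, and apply Lemma~\ref{lm:magnify} to the constant family. The descendants of a symmetry are symmetries. So for each small $s$ we get a symmetry $\psi_s$ on $B$ satisfying \eqref{eq:size}. Along a sequence $s\to0$, the maps $(\psi_s-\id)/s$ converge to a non-zero holomorphic vector field $\xi$. For small $u>0$, the iterates $\psi_s^{\lfloor u/s\rfloor}$ converge on $\frac12B$ to the time $u$ map of $\xi$. This map is therefore a symmetry, which contradicts rigidity.

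Suppose now that $\xi\ne0$ in (2). Choose $B$ and $c_0$ as in Fact~\ref{fact:BD}, with $\xi$ nowhere zero on $\bar B$. Choose $\eps$ small, with $\eps^\alpha<c_0$, and then $p$, so that there are $N\ge c_0d^{kp}$ branches $h^i$ which are $\eps$-Lipschitz.

Put $\delta(\psi)=|\psi^*\mu_f-\mu_f|(B)$. The $i$-th child of $\psi$ satisfies $\delta(\psi')=d^{kp}|\psi^*\mu_f-\mu_f|(h^i(B))$. Hence some child satisfies
\[\delta(\psi')\le c_0^{-1}\delta(\psi)\qquad\text{and}\qquad\inf_B|\psi'-\id|\ge\eps^{-1}\inf_B|\psi-\id| .\]
Fix $s_1\le s_0$. Starting from $\psi_s$, follow such children until the size reaches $s_1$. This takes a finite number $l$ of steps, with $s\le C\eps^l$, and $l\to\infty$ as $s\to0$. The last map satisfies \eqref{eq:size} for $s_1$, and
\[\delta\le Cs^\alpha c_0^{-l}\le C(\eps^\alpha/c_0)^l\longrightarrow0 .\]
Letting $s\to0$, we get a symmetry which satisfies \eqref{eq:size} for $s_1$. As $s_1$ is arbitrarily small, this contradicts (1).
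\end{proof}

\subsection{From a local map to a correspondence}

\begin{proposition}\label{pr:algebraic}
Let $f$ and $g$ be endomorphisms of degrees $d$ and $e$, with $f$ rigid. Let $\phi$ be an injective holomorphic map on a connected open set meeting $J_f$, such that $\phi^*\mu_g=c\mu_f$ with $c>0$. Then the graph of $\phi$ lies on a correspondence which is preperiodic under $f^p\times g^q$, for some $p,q\geq1$ with $d^p=e^q$.
\end{proposition}

\begin{proof}
Take $B$ as in Fact~\ref{fact:BD}. For large $n$, define $m=m(n)$ by $e^m\le d^n<e^{m+1}$, and put $\Phi_n=(f^n,g^m\circ\phi)$. Let $\Theta_n$ be the pullback by $\Phi_n$ of the product K\"ahler form. By CLN,
\begin{equation}\label{eq:volume}
\int_B\Theta_n^j\wedge\omega^{k-j}\le Cd^{jn},\qquad0\le j\le k .
\end{equation}
For each of the inverse branches $h:3B\to\frac14B$ of $f^n$, put $\phi_h=g^m\circ\phi\circ h$. Then $\phi_h^*\mu_g=c\,(e^m/d^n)^k\mu_f$, and \eqref{eq:volume} gives $\sum_h\int_{3B}\phi_h^*\omega\wedge\omega^{k-1}\le Cd^{kn}$. So there is $C_1$, independent of $n$, such that $\phi_h^*\omega$ has mass at most $C_1$ for at least $c_0d^{kn}/2$ branches.

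When $n$ varies, the maps $\phi_h$ with this bound form a finite set. Otherwise, by Fact~\ref{fact:compact}, a sequence of distinct such maps converges, outside a proper analytic subset of $B$, to a map $\phi_\infty$. The measure $\phi_\infty^*\mu_g$ is a positive multiple of $\mu_f$, so $\phi_\infty$ is invertible near a typical point of $J_f$. There, the symmetries $\phi_\infty^{-1}\circ\phi_h$ contradict Proposition~\ref{pr:isolated}.

Hence there is a map $\phi'$ such that, for infinitely many $n$, we have $\phi_h=\phi'$ for at least $c_1d^{kn}$ branches, with $c_1>0$. Let $\chi\geq0$ be a cutoff function in $B$ which equals $1$ on $\frac14B$. The positive currents $d^{-kn}(\Phi_n)_*\chi$ on $\P^k\times\P^k$ have bidimension $(k,k)$. By \eqref{eq:volume} and the Cauchy--Schwarz inequality, their mass is bounded and the mass of their boundary is $O(d^{-n/2})$. A limit value is thus positive and closed, and its Lelong number is at least $c_1$ along the graph of $\phi'$. By the theorems of Siu and Chow, the Zariski closure $Z'$ of this graph has dimension $k$.

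Let $Z$ be the Zariski closure of the graph of $\phi$. For infinitely many $n$, the finite map $f^n\times g^{m(n)}$ sends $Z$ onto $Z'$. So $Z$ and $Z'$ are correspondences. Comparing two distant values of $n$, we see that $Z'$ is invariant under some $f^p\times g^q$ with $p,q\ge1$. The degree of this map on $Z'$ equals both $d^{kp}$ and $e^{kq}$. Finally, the forward images of $Z$ are components of the preimage of $Z'$ under a fixed map $f^n\times g^m$, so there are finitely many of them.
\end{proof}

\subsection{Examples of rigid maps}
By Levin's theorem \cite[Theorem~1]{Levin}, a rational map is rigid unless it is a Latt\`es, Chebyshev or power map. In particular, it is rigid if it is not postcritically finite.

\begin{proposition}\label{pr:product}
Let $R$ be a rigid rational map. Then the map induced by $R\times\dots\times R$ on $\mathrm{Sym}^k\P^1=\P^k$ is rigid. If $R$ is a polynomial, the polynomial endomorphism $R\times\dots\times R$ of $\C^k$ is also rigid.
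\end{proposition}

\begin{proof}
In both cases, outside a proper algebraic set, the equilibrium measure is locally a multiple of $\mu=\mu_R\otimes\mu'$, where $\mu'=\mu_R^{\otimes(k-1)}$. Let $\xi=(\xi_1,\xi')$ be a holomorphic vector field on a polydisc meeting $J_R^k$, whose real flow multiplies $\mu$ by constants. Suppose for instance that $\xi_1\ne0$. Viewing $\xi$ as a real derivation, there is a constant $c$ such that $\int\xi\theta\,d\mu=c\int\theta\,d\mu$ for all test functions $\theta$.

Choose $z'_0\in J_R^{k-1}$ with $\xi_1(\cdot,z_0')\ne0$, and a cutoff function $\chi\geq0$ supported near $z'_0$ with $\int\chi\,d\mu'=1$. If its support is small, the holomorphic vector field $\eta=\int\xi_1(\cdot,z')\chi(z')\,d\mu'(z')$ is non-zero. Taking $\theta=\varphi(z_1)\chi(z')$, we get
\[\int\eta\varphi\,d\mu_R=\int\varphi H\,d\mu_R,\qquad\text{where}\quad H(z_1)=c-\int(\xi'\chi)(z_1,z')\,d\mu'(z').\]
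The function $H$ is smooth, so the time $s$ map of $\eta$ multiplies $\mu_R$ by a density $1+O(s)$. This contradicts Proposition~\ref{pr:isolated}~(2).
\end{proof}

The next criterion is not used in the proofs. It shows that our assumptions are typically satisfied.

\begin{proposition}\label{pr:criterion}
Let $f$ be an endomorphism of $\P^k$ whose Julia set misses some algebraic hypersurface. Assume that there is a repelling periodic point $x\in J_f$, outside the postcritical set, whose multipliers satisfy $\lambda_i\ne\bar\lambda_j$ for all $i,j$. Then $f$ is rigid.

Lebesgue almost every polynomial endomorphism of degree $d$ satisfies these assumptions and has no exceptional point in $\C^k$.
\end{proposition}

\begin{proof}
The germs at $x$ of holomorphic vector fields whose real flow multiplies $\mu_f$ by constants form a real Lie algebra. Let $\mathfrak v$ be the space of their values at $x$. The preimages of $x$ are dense in $J_f$ and are not critical. So if $f$ is not rigid, then $\mathfrak v\ne0$.

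The space $\mathfrak v$ is invariant under the differential $A$ of the return map. By the assumption on the multipliers, multiplication by $\sqrt{-1}$ is a real polynomial in $A$. So $\mathfrak v$ is a complex subspace. Choose finitely many fields whose values span $\mathfrak v$. By Nagano's theorem \cite{Nag}, the local orbit of $x$ under their flows is a real analytic manifold with tangent space $\mathfrak v$ at $x$. It is contained in $J_f$, and it is complex because the flows are holomorphic. Since $J_f$ is a compact subset of an affine variety, Cauchy's estimates show that the powers of $A$ are bounded on $\mathfrak v$. This is impossible, as $x$ is repelling.

The points of $\C^k$ of a given period form a variety, each component of which is finite and surjective over the space of polynomial endomorphisms. Specialize to $P\times\dots\times P$, where $P=z^d+c$ and $c\to\infty$. For these maps, no periodic point of $\C^k$ is postcritical, and all the multipliers tend to infinity. So no periodic point is persistently postcritical, and no multiplier is constant. Each relation $\lambda_i=\bar\lambda_j$ then defines a negligible set. Finally, an exceptional set which meets $\C^k$ contains a periodic point of $\C^k$ by \cite{Fak}, and this point is postcritical.
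\end{proof}

\section{Pairs with the same bifurcations are related}\label{sec:related}

\subsection{Proof of Theorem~\ref{tm:measures}}
We may assume that all the parameters in $E$ are generic. Proposition~\ref{pr:similar} gives $t_0\in E$, branches $\tau_j$ and a map $\phi$ with $\phi^*\mu_{g_{t_0}}=c\mu_{f_{t_0}}$. By Proposition~\ref{pr:algebraic}, the graph of $\phi$ lies on a correspondence $Z$ which is preperiodic under $f_{t_0}^p\times g_{t_0}^q$, with $d^p=e^q$. By \S\ref{sec:general}, this proves (1).

Let $Y$ be the union of $Z$ and of its forward images. It deforms to a flat holomorphic family of algebraic sets $Y_t$, for $t$ near $t_0$, with
\[(f_t^p\times g_t^q)(Y_t)\subset Y_t .\]
Indeed, $Y$ is defined over a finitely generated extension of $\bar\Q$. So it is the fiber, at a generic point, of a flat family of forward invariant subschemes parametrized by a $\bar\Q$-variety $V'$ dominating $V$. The map $V'\to V$ is a submersion at this point, so $\theta$ lifts to $V'$ near $t_0$. If $f_t$ and $g_t$ do not depend on $t$, we simply take $Y_t=Y$.

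Both projections of $Y$ are unramified coverings outside proper algebraic sets. So we can choose a smaller ball $B$ as in \S\ref{sec:magnify} such that, for $t\in\Omega$, the set $Y_t\cap(2B\times\P^k)$ is a disjoint union of graphs of injective maps $\phi^1_t,\dots,\phi^r_t$. These maps depend holomorphically on $t$, and $\phi^1_{t_0}=\phi$. Replacing $(p,q)$ by a multiple and shrinking $\Omega$, we may use the same integer $p$ in \S\ref{sec:magnify}.

\begin{lemma}\label{lm:alternative}
One of the following holds.
\begin{enumerate}
\item[(a)] For some $n$ and $m$, we have $(a_n(t),b_m(t))\in Y_t$ on a non-empty open set of parameters, and the two pairs are related.
\item[(b)] For every $s\in(0,s_0]$, there are a map $\psi_s$ satisfying \eqref{eq:size}, an index $i$ with $(\phi^i_{t_0})^*\mu_{g_{t_0}}=c\mu_{f_{t_0}}$, and inverse branches $\tau'_j:B\to\Lambda$ of maps $a_{n'_j}$, such that
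\[\tau_j'\to t_0,\qquad b_{m'_j}\circ\tau_j'\to\phi^i_{t_0}\circ\psi_s,\qquad e^{m_j'}/d^{n_j'}\to\kappa\]
for suitable integers $m'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a state $(\tau,\psi)$ has type $(n,m,i)$ if, for $x\in B$,
\[a_n(\tau(x))=x\qquad\text{and}\qquad b_m(\tau(x))=\phi^i_{\tau(x)}(\psi(x)).\]
For large $j$, the second equation defines $\psi_j$ so that $(\tau_j,\psi_j)$ has type $(n_j,m_j,1)$, and $\psi_j\to\id$.

Suppose that $\psi_j=\id$ for some $j$. For $t\in\tau_j(B)$, the point $(a_{n_j}(t),b_{m_j}(t))$ lies on the component of $Y_t$ containing the graph of $\phi^1_t$. This component is a preperiodic correspondence, and so are the components of its preimage under $f_t^{n_j}\times g_t^{m_j}$. Taking $t$ generic gives (a).

Otherwise, let $h_t$ be one of the $N$ branches. Since $Y_t$ is forward invariant, we have $g_t^q\circ\phi^i_t\circ h_t=\phi_t^{i'}$ on $2B$, for an index $i'$ which does not depend on $t$. By \eqref{eq:expand}, the corresponding child of a state of type $(n,m,i)$ has type $(n+p,m+q,i')$. Since $d^p=e^q$, the ratio $e^m/d^n$ is unchanged, and the equation $(\phi^i_{t_0})^*\mu_{g_{t_0}}=c\mu_{f_{t_0}}$ passes from $i$ to $i'$.

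For large $j$, Lemma~\ref{lm:magnify} gives a descendant $(\tau_j',\psi_j')$ of $(\tau_j,\psi_j)$ satisfying \eqref{eq:size}. We have $\tau_j'(B)\subset\tau_j(B)$, so $\tau'_j\to t_0$. After extraction, the index $i$ is constant and $\psi_j'$ converges locally uniformly to a map $\psi_s$. This gives (b).
\end{proof}

We can now prove (2). In case (b), apply \eqref{eq:limit} to both sides of $\mu_b=\rho\mu_a$. We get $c\,\psi_s^*\mu_{f_{t_0}}=\kappa^k\rho(t_0)\mu_{f_{t_0}}$. The maps $\psi_s$ are then symmetries which tend to the identity and are different from it. This contradicts Proposition~\ref{pr:isolated}~(1), so (a) holds. \qed

\subsection{Proof of Theorem~\ref{tm:sets}}
The set $K_{f_t}$ does not depend continuously on $t$, so the equality $M_a=M_b$ does not pass to the limit. Only two inclusions survive, and they will be enough thanks to Lemma~\ref{lm:envelope}. We first check that correspondences respect filled Julia sets.

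\begin{lemma}\label{lm:K}
Let $f$ and $g$ be polynomial endomorphisms without exceptional points in $\C^k$, intertwined by $Z$. For $(x,y)\in Z$, we have $x\in K_f$ if and only if $y\in K_g$.
\end{lemma}

\begin{proof}
Replacing the maps by iterates and $Z$ by a forward image, we may assume that $Z$ is invariant under $F=f\times g$. By symmetry, it is enough to exclude that $x\in K_f$ and $y\notin K_g$. In that case the orbit of $(x,y)$ accumulates on a point $(x',y')\in Z$, with $x'\in K_f$ and $y'$ in the hyperplane at infinity $H_\infty$.

Let $D$ be the degree of the first projection $\pi:Z\to\P^k$, and let $X=\pi(Z\cap(\P^k\times H_\infty))$. This is a proper algebraic subset of $\P^k$. A general point of $Z$ has $d^{kn}$ preimages in $Z$ under $F^n$, with at least $d^{kn}/D$ distinct first coordinates. Let this point tend to $(x',y')$. Since $g^{-1}(H_\infty)=H_\infty$, these first coordinates accumulate only on $X$. So $d^{-kn}(f^n)^*\delta_{x'}$ gives mass at least $1/D$ to $X$, for every $n$. As $\mu_f(X)=0$, the point $x'$ is exceptional, a contradiction.
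\end{proof}

By Corollary~\ref{cor:class}, the measures $\mu_a$ and $\mu_b$ have the same negligible sets. We can therefore run the construction of the previous paragraph at a generic parameter $t_0$ which satisfies the assumptions of Theorem~\ref{tm:sets}. Write $\mu$, $K$ and $G$ for the objects attached to $f_{t_0}$. Suppose that case (b) of Lemma~\ref{lm:alternative} holds.

By \eqref{eq:limit}, every $x\in\supp\mu\cap B$ is a limit of points $x_j$ with $\tau_j'(x_j)\in\supp\mu_a\subset M_b$. The set $\{(t,y):y\in K_{g_t}\}$ is closed, so $\phi^i_{t_0}(\psi_s(x))\in K_{g_{t_0}}$. By Lemma~\ref{lm:K}, we get $\psi_s(x)\in K$. In the same way, every $x\in\supp\psi_s^*\mu$ is a limit of points $x_j$ with $\tau'_j(x_j)\in\supp\mu_b\subset M_a$, so $x\in K$.

Thus the Monge--Amp\`ere measures of $G$ and of $G\circ\psi_s$ are both carried by the common zero set of these functions. Moreover $|G\circ\psi_s-G|\le Cs^\alpha$, where $\alpha$ is a H\"older exponent of $G$. Apply Lemma~\ref{lm:envelope} on $\frac12B$ with $A=1$, in both directions. We obtain
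\[|\psi_s^*\mu-\mu|(\tfrac14B)\le Cs^\alpha .\]
By \eqref{eq:size}, the maps $(\psi_s-\id)/s$ have a non-zero limit along a sequence $s\to0$. This contradicts Proposition~\ref{pr:isolated}~(2). So (a) holds and the pairs are related.

For the last assertion, take $\Lambda=U$, the constant families, $a=\id$ and $b=\sigma$. Then $Y_t=Y$. By (a) and analytic continuation, the graph of $\sigma$ lies on a component of $(f^n\times g^m)^{-1}(Y)$. \qed

\subsection{Rational maps and simultaneous preperiodicity}
We use the following form of the theorem of Medvedev and Scanlon \cite{MS}, see also \cite{GNY}. Consider a product of rational maps of the same degree, none of which is a Latt\`es, Chebyshev or power map. Then every proper irreducible periodic subvariety has a non-dominant projection to some pair of coordinates. This has the following consequence.

\begin{fact}\label{fact:MS}
Let $R$ and $R'$ be rational maps which are not postcritically finite. Suppose that an irreducible subvariety of $(\P^1)^k\times(\P^1)^k$ of dimension $k$ dominates both factors and is periodic under $(R^p,\dots,R^p,R'^q,\dots,R'^q)$. Then $R$ and $R'$ are intertwined.
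\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
Outside a proper analytic subset, we can mark the critical points $c_i$ locally. Then $T_\bif=\sum T_i$, where $T_i$ is the bifurcation current of $c_i$, and $T_i^2=0$, see \cite{DF}. So $\mu_\bif$ is the sum, over the sets $I$ of $k$ indices, of the measures $k!\bigwedge_{i\in I}T_i$. Each of these is the bifurcation measure of the symmetric product of $R_t$, marked by the point $\sum_{i\in I}[c_i]$ of $\mathrm{Sym}^k\P^1$. The same holds for $R'_t$. On some ball, one of the measures of the first family and one of the second are not mutually singular.

Both bifurcation currents are non-zero, so $R_t$ and $R'_t$ are not postcritically finite for very general $t$. By Proposition~\ref{pr:product} and Theorem~\ref{tm:measures}~(1), their symmetric products are intertwined. The preimage in $(\P^1)^{2k}$ of a periodic correspondence has a periodic component, to which Fact~\ref{fact:MS} applies. The conclusion extends from the ball to $\Lambda$ as in \S\ref{sec:general}.

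For $d\ge4$, there is a Zariski dense open subset of the moduli space in which two intertwined maps are conjugate. This follows from work of Pakovich, see \cite[Theorem~3.3]{JXmult}. If $\sigma^*\mu_\bif$ and $\mu_\bif$ are not mutually singular, we deduce that $\sigma(t)=t$ for very general $t$ in a ball. Hence $\sigma=\id$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
The parameters in question form a union of $\bar\Q$-subvarieties. So they contain a sequence of algebraic points which eventually leaves every proper subvariety. Since $\mu_a$ and $\mu_b$ are non-zero, the graphs of $a$ and $b$ are non-degenerate in the sense of Yuan and Zhang. By their equidistribution theorem \cite[Theorem~6.2.3]{YZ}, the Galois orbits of our sequence equidistribute towards $\mu_a/\mu_a(\Lambda)$, and also towards $\mu_b/\mu_b(\Lambda)$. So these measures are equal, and Theorem~\ref{tm:measures}~(2) applies.
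\end{proof}

\section{The strong bifurcation locus has no hidden symmetry}\label{sec:Sbif}

In this section $k=d-1$, and $P_t$ is the polynomial with coefficients $t\in\mathrm{Poly}_d$. Let $\cC$ be the connectedness locus, which is compact. It is the zero set of the continuous psh function $G_\bif(t)=\max_iG_{P_t}(c_i(t))$, where $c_1,\dots,c_k$ are the critical points. Dujardin and Favre \cite{DF} proved that
\[S_\bif=\supp(dd^cG_\bif)^k .\]
On a ball where the critical points are simple, the family $P_t\times\dots\times P_t$ and the point $a=(c_1,\dots,c_k)$ form a polynomial pair, with $G_a=G_\bif$ and $M_a=\cC$. To use the previous section, we have to recover a piece of $\cC$ from a piece of $S_\bif$.

\subsection{A local maximum principle}

\begin{proposition}\label{pr:hull}
Let $U$ be an open set meeting $S_\bif$, and let $v$ be a continuous psh function on $U$ with $v\le0$ on $S_\bif\cap U$. Then there is an open set $U'\subset U$ meeting $S_\bif$ such that $v\le0$ on $\cC\cap U'$.
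\end{proposition}

\begin{proof}
We cut a small compact piece out of $\cC$ along hypersurfaces on which a critical point is prerepelling.

Choose a Misiurewicz parameter $t_0\in U$ with simple critical points. Choose $m$ and $p$ such that each $x_i=P_{t_0}^m(c_i)$ is a repelling fixed point of $P_{t_0}^p$, and let $x_i(t)$ be its continuation. Fix a small disc $\Delta_i$ around $x_i$ such that, for $t$ near $t_0$, the point $x_i(t)$ is the only one whose orbit under $P_t^p$ stays in $\Delta_i$.

We use standard facts from \cite{DH}. The set $K_{P_{t_0}}$ is a dendrite. Every arc in it has a subarc which some iterate maps onto an edge of the Hubbard tree. On this tree $P_{t_0}$ is an expanding Markov map, so each edge contains preperiodic points falling into infinitely many cycles. Hence any two points of $K_{P_{t_0}}$ are separated by two external rays with a common landing point, which is prerepelling and whose orbit avoids the critical points.

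By compactness, finitely many such pairs of rays separate $x_i$ from $K_{P_{t_0}}\setminus\Delta_i$. Let $D_i$ be the component of their complement which contains $x_i$. The closed rays, together with the finite orbits of their landing points, move holomorphically for $t$ near $t_0$. So does $D_i=D_i(t)$.

Choose a closed ball $\bar U_0\subset U$ around $t_0$ on which all this holds. By upper semicontinuity of $K_{P_t}$, we may assume that $\overline{D_i(t)}\cap K_{P_t}\subset\Delta_i$ on $\bar U_0$. The parameters satisfying $P_t^{m+p}(c_i)=P_t^m(c_i)$ for all $i$ form a bounded algebraic set, which is finite. We may assume that $t_0$ is the only one in $\bar U_0$. The compact sets
\[Q_n=\big\{t\in\cC\cap\bar U_0:\ P_t^{m+jp}(c_i(t))\in\overline{D_i(t)}\ \text{ for }1\le i\le k,\ 0\le j\le n\big\}\]
are neighborhoods of $t_0$ in $\cC$, and they decrease to $\{t_0\}$. Fix $n$ such that $Q=Q_n$ lies in the open ball $U_0$. We prove that $v\le0$ on $Q$.

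Let $\eps>0$, and let $t_1$ maximize $v+\eps\|t\|^2$ on $Q$. It is enough to show that $t_1\in S_\bif$. The function $u=v+\eps\|t\|^2-\frac\eps2\|t-t_1\|^2$ is strictly psh, and it has a strict maximum on $Q$ at $t_1$.

Let $I$ be the set of indices $i$ such that $P_{t_1}^{m+jp}(c_i)\in\partial D_i(t_1)$ for some $j\le n$. For the first such $j$, this point is a landing point $z(t_1)$. Consider the $|I|$ equations $P_t^{m+jp}(c_i(t))=z(t)$ obtained in this way. At their solutions, the points $c_i$ with $i\in I$ are prerepelling. Every solution which lies in $\cC$ and is close to $t_1$ belongs to $Q$, because the remaining conditions are either open or preserved by the holomorphic motion.

If $|I|=k$, then $t_1$ is a Misiurewicz parameter and we are done. Otherwise put $r=k-|I|$. Let $W$ be an analytic set of pure dimension $r$ through $t_1$ which consists of solutions, and let $\Delta$ be a small ball around $t_1$. On $W$, we have $G_\bif=\max_{i\notin I}G_{P_t}(c_i)$. Adding a constant to $u$, we may assume that $u(t_1)>0$ and that $u<0$ on $\cC\cap W\cap\partial\Delta$. For small $\eta>0$, the function $\max(G_\bif,\eta u)$ equals $G_\bif$ near $W\cap\partial\Delta$, and equals $\eta u$ near $t_1$. By Stokes' theorem,
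\[\int_{W\cap\Delta}(dd^cG_\bif)^r=\int_{W\cap\Delta}\big(dd^c\max(G_\bif,\eta u)\big)^r>0 .\]

So, on a component of the regular part of $W\cap\Delta$, the pair on $\P^r$ formed by $P_t\times\dots\times P_t$ and $(c_i)_{i\notin I}$ has a non-zero bifurcation measure. Apply Proposition~\ref{pr:similar} to two copies of this pair. The ball $B$ that it provides contains a repelling periodic point, with continuation $y(t)$. Since $\tau_j$ tends to a constant, the equation $x=y(\tau_j(x))$ has a solution for large $j$. At the parameter $\tau_j(x)\in W\cap\Delta$, all the critical points are prerepelling. As $\Delta$ is arbitrarily small, we conclude that $t_1\in S_\bif$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:Sbif}}
Apply Proposition~\ref{pr:hull} to $G_\bif\circ\sigma$. Then apply it to $G_\bif\circ\sigma^{-1}$, on the image of the open set just obtained. We find a ball $\Lambda\subset U$ meeting $S_\bif$ on which $\sigma^{-1}(\cC)=\cC$. We may assume that $P_t$ and $P_{\sigma(t)}$ have simple critical points for $t\in\Lambda$.

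The polynomial pairs defined by the critical points of $P_t$ and of $P_{\sigma(t)}$ have the same Mandelbrot set. By Corollary~\ref{cor:class}, their bifurcation measures, which are non-zero, have the same negligible sets. By Proposition~\ref{pr:product}, Theorem~\ref{tm:measures}~(1) and Fact~\ref{fact:MS}, the polynomials $P_t$ and $P_{\sigma(t)}$ are intertwined for very general $t\in\Lambda$.

Favre and Gauthier \cite[\S3.5]{FG} proved that there is a Zariski dense open subset of $\mathrm{Poly}_d$ in which two intertwined polynomials are affinely conjugate. Since $\sigma$ is open, both $t$ and $\sigma(t)$ lie in this subset for very general $t$. An affine conjugacy between monic centered polynomials is the multiplication by a $(d-1)$-th root of unity. So $\sigma(P)(z)=\zeta^{-1}P(\zeta z)$ holds with the same $\zeta$ on a set which is dense in some open set, and therefore on all of $U$.

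Finally, every open piece of the Julia set of an endomorphism contains a repelling periodic point, and every open piece of the Julia set of a H\'enon map contains a saddle periodic point. Near such a point, the return map is a local biholomorphism of infinite order which preserves the Julia set. We have just seen that $S_\bif$ has no such symmetry. \qed

\end{document}
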